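# Gromov–Hausdorff limits of Kähler–Ricci flows and Ricci-flat metrics in polarized Calabi–Yau degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han proved that the time slices of the rescaled Kähler–Ricci flows on a polarized Calabi–Yau degeneration are Gromov–Hausdorff precompact. We prove that they converge, without passing to a subsequence, at every time $t\in[0,\infty]$. The case $t=\infty$ is that of the Ricci-flat metrics. For $t>0$ the limit is a quotient of the essential skeleton by a Hölder map with connected fibres, and it is rectifiable of the same dimension as the skeleton. If this dimension is at most two, the map is a homeomorphism.

## 1. Introduction

### 1.1 Setting

Let $\mathcal X\subset\mathbb P^N\times\mathbb D$ be a closed complex submanifold of dimension $n+1$, with projection $s:\mathcal X\to\mathbb D$. Assume that:

- the fibres $X_s$, $s\ne0$, are smooth and connected;
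- $X_0=\sum D_i$ is a reduced simple normal crossing divisor;
- $K_{\mathcal X/\mathbb D}$ has a section $\Omega$ with divisor $\sum e_iD_i$, where $\min e_i=0$.

Every meromorphic polarized Calabi–Yau degeneration has this form after a base change and after replacing the polarization by a multiple. We always take $|s|$ small. Put
$$
\lambda=|\log|s||,\qquad \omega_s=\frac1{2\lambda}\,i\partial\bar\partial\log\sum|Z_k|^2\Big|_{X_s},\qquad
\mathrm{MA}(u)=\frac{(\omega_s+i\partial\bar\partial u)^n}{\int_{X_s}\omega_s^n},
$$
where the $Z_k$ are homogeneous coordinates. Let $\mu_s$ be the probability measure proportional to $i^{n^2}\Omega\wedge\bar\Omega|_{X_s}$. Up to a constant rescaling, the flow of [Han] is
$$
\partial_t\varphi_{s,t}=F_{s,t}:=\log\frac{\mathrm{MA}(\varphi_{s,t})}{\mu_s},\qquad \varphi_{s,0}=0 .
$$
By [Cao], $\omega_{s,t}=\omega_s+i\partial\bar\partial\varphi_{s,t}$ exists for all $t$ and tends to the Ricci-flat metric $\omega_{s,\infty}$. Let $\mathbf X_{s,t}=(X_s,d_{s,t},\nu_{s,t})$ be the associated metric space with its normalized volume measure.

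A *stratum* $Y$ is a connected component of an intersection of some of the $D_i$. It gives a simplex $\Sigma_Y$ of the dual complex. The *essential skeleton* $S$ is the subcomplex spanned by the vertices with $e_i=0$. It is connected and of pure dimension $m\le n$ [NX]. The measures $\mu_s$ converge to a probability measure $\mu_0$ on $S$, which is a positive multiple of Lebesgue measure on each $m$-face [BJ]. A *chord* is a nondegenerate intersection of a closed $m$-face with a line parallel to one of its edges.

### 1.2 Previous results

Han [Han] proved a uniform $L^\infty$ estimate for $\varphi_{s,t}$. From it he deduced a uniform diameter bound, a bound $\nu_{s,t}(B(p,r))\ge cr^\gamma$ with $\gamma>2n$, and Gromov–Hausdorff convergence *along subsequences* for each fixed $t$ [Han, Theorem 1.4]. The limits are not identified there.

More is known for $t=\infty$.

- Li and Tosatti [LT] proved two-sided diameter bounds when $m\ge1$.
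- Li [Li3] proved that the potentials converge to the non-Archimedean Calabi–Yau potential.
- For $m=n$, Li [Li4] proved the metric SYZ conjecture, using a theorem of Blum and Liu. This describes the metric on a region of almost full measure.
- The global limit is known in special cases, including K3 surfaces and abelian varieties [GW, OO] and certain hypersurface families with $m=1$ [SZ].

The conjectural picture of Kontsevich and Soibelman [KS] is that the limit exists and is the skeleton. Independence of the subsequence is stated as a conjecture in [Li2], and the dimension $m$ is stated as an expectation in [Li3]. To my knowledge both were open in general.

### 1.3 New results

**Theorem A.** *For every $t\in[0,\infty]$, the spaces $\mathbf X_{s,t}$ converge in the measured Gromov–Hausdorff topology as $s\to0$, without passing to a subsequence, to a compact space $\mathbf Z_t=(Z_t,d_t,\nu_t)$. The space $Z_0$ is a point. For every $\delta>0$:*

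1. *The convergence is uniform for $t\in[\delta,\infty]$, and $t\mapsto\mathbf Z_t$ is continuous there. In particular the limits $s\to0$ and $t\to\infty$ commute.*
2. *For $t\ge\delta$ and $r\le1$ we have $\nu_{s,t}(B(p,r))\ge c_\delta r^{2n}$. The exponent $2n$ is optimal.*

The next statement uses the logarithm maps $\mathrm{Log}:X_s\to S$ recalled in §2.

**Theorem B.** *Let $t\in(0,\infty]$. There are a function $F_t\in C(S)$, with $F_\infty=0$, and a surjection $P_t:S\to Z_t$, which is $\frac12$-Hölder on each closed face, such that $\nu_t=(P_t)_*(e^{F_t}\mu_0)$ and the following hold.*

1. *$d_{s,t}(p,q)-d_t(P_t\mathrm{Log}\,p,P_t\mathrm{Log}\,q)\to0$ in $L^1(\mu_s\otimes\mu_s)$.*
2. *Up to a null set, $S$ is a countable union of Borel sets on which $P_t$ is bi-Lipschitz. Thus $\mathbf Z_t$ is a rectifiable metric measure space of dimension exactly $m$.*
3. *The fibres of $P_t$ are connected, and $P_t$ is injective on a set containing almost every chord.*
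4. *If $m\le2$, then $P_t$ is a homeomorphism. Here $n$ is arbitrary.*

Part 4 covers, for example, all non-maximal degenerations of Calabi–Yau threefolds. I do not prove that $P_t$ is injective everywhere when $m\ge3$. Han's volume bound has a worse exponent than ours, but unlike ours it is uniform as $t\to0$.

The main idea is that the Green operator is the Hessian of the Legendre transform of the Monge–Ampère energy, with an error term uniform in $s$. This Legendre transform has a limit for algebraic reasons. Hence the Green operators have a unique limit. They determine the heat semigroup, and therefore the distance.

**Conventions.** The Riemannian metric of a Kähler form $\omega$ is $2\omega(\cdot,J\cdot)$. Then $\Delta=\mathrm{tr}_\omega\, i\partial\bar\partial$ is the Laplace–Beltrami operator, and the flow is $\partial_tg=-2\,\mathrm{Rc}$. Constants $c,C>0$ are independent of $s$.

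## 2. A compactness lemma

Let $Y$ be a stratum contained in exactly $l+1$ of the $D_i$. Let $Y^\circ$ be the connected set of its points that lie on no other $D_i$. A *$Y$-chart* is a coordinate polydisc $U=\{|z_k|<1\}\subset\mathcal X$ centred on $Y^\circ$, with coordinates extending past $\bar U$, such that:

- $z_0\cdots z_l=c_Us$ for a constant $c_U\ne0$;
- each $z_k$ is a quotient of two sections of some $\mathcal O(d)$, with denominator nonzero on $U\setminus X_0$.

Such charts exist at every point of $Y^\circ$. Choose $z_1,\dots,z_n$ using global generation of $\mathcal O(d)\otimes\mathcal O(-D_i)$, put $z_0=s/(z_1\cdots z_l)$, and rescale.

Put $\lambda'=|\log|c_Us||=\lambda+O(1)$. Write $z_k=e^{-\lambda'\xi_k+i\theta_k}$ for $k\le l$, and $z'=(z_{l+1},\dots,z_n)$. Then $(\xi,\theta,z')$ identifies $X_s\cap U$ with the product of the open simplex $\Sigma_Y^\circ$, an $l$-torus and a polydisc. Let $\mathfrak m_U$ be the normalized product measure. Call $U$ *essential* if $\Sigma_Y$ is an $m$-face of $S$.

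The local computations of [BJ, §§2–3] give Borel maps $\mathrm{Log}:X_s\to S$ with the following properties. (Compose their map to the dual complex with a nearest-point projection to $S$.)

- **(L1)** On an essential chart, $\mu_s\asymp\mathfrak m_U$ and $\mathrm{Log}=\xi+O(1/\lambda)$.
- **(L2)** For each $\varepsilon>0$, finitely many essential charts carry $\mu_s$-mass at least $1-\varepsilon$ for all small $s$.
- **(L3)** $\mathrm{Log}_*\mu_s\to\mu_0$ weakly.

Given $s_j\to0$, write $X_j=X_{s_j}$ and $\mu_j=\mu_{s_j}$. For functions $h_j$ on $X_j$ and $h\in C(S)$, we write $h_j\to h$ if
$$
\sup_j\|h_j\|_\infty<\infty\qquad\text{and}\qquad \int|h_j-h\circ\mathrm{Log}|\,d\mu_j\to0 .
$$
This convergence is compatible with sums, products, composition with continuous functions, and integration. Every $h\in C(S)$ is a limit of smooth functions with the same upper and lower bounds.

The next lemma uses cohomological control of Dirichlet energy, in the spirit of [LT].

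**Lemma 2.1.** *Let $\Theta_j$ be Kähler metrics on $X_j$ in the class $A[\omega_{s_j}]$. Let $h_j$ be $1$-Lipschitz for $\Theta_j$, with $|h_j|\le A$.*

*(a) A subsequence converges to some $h\in C(S)$. It satisfies $|h(a)-h(b)|\le C_A|a-b|^{1/2}$ on each face, and $\int_\ell|h'|^2\le C_A$ on each chord $\ell$.*

*(b) After passing to a subsequence depending only on $(\Theta_j)$, there is a finite measure $\beta$ such that all such limits satisfy $|\nabla h|^2d\xi\le\beta$ on the open $m$-faces.*

*Part (a) also holds for smooth $\omega_{s_j}$-psh functions with $|h_j|\le A$.*

*Proof.* For the last assertion, note that $2\omega_{s_j}+i\partial\bar\partial e^{h_j-A}$ is Kähler and dominates $e^{-2A}i\partial h_j\wedge\bar\partial h_j$. So it reduces to the Lipschitz case.

*Step 1: one chart.* Consider two kinds of curves in $X_j\cap U$: annuli on which only two of $z_0,\dots,z_l$ vary, and discs on which only one coordinate of $z'$ varies. Each is open in a one-dimensional component of an intersection of $n-1$ divisors of bounded degree on $X_j$. By Bézout's inequality that component has bounded degree, so its $\Theta_j$-area is at most $C/\lambda$. The same bound holds for the Dirichlet energy of $h_j$ on the curve.

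An annulus has conformal coordinate $-\lambda'x+i\vartheta$, where $x$ parametrizes a line in $\Sigma_Y$ parallel to an edge. Conformal invariance gives
$$
\iint|\partial_x|^2_{\Theta_j}\,dx\,d\vartheta\le C,\qquad
\iint\big(|\partial_xh_j|^2+\lambda^2|\partial_\vartheta h_j|^2\big)\,dx\,d\vartheta\le C. \tag{2.1}
$$
Let $\bar h_j(\xi)$ be the average of $h_j$ over $(\theta,z')$. The Poincaré inequality in these variables gives
$$
\int|h_j-\bar h_j|^2\,d\mathfrak m_U\le C/\lambda .
$$
By (2.1), $\int|\partial_x\bar h_j|^2\le C$ on every line parallel to an edge. Two points $a,b\in\Sigma_Y^\circ$ are joined in $\Sigma_Y^\circ$ by at most $l$ segments on such lines, of total length at most $C|a-b|$. So the $\bar h_j$ are uniformly $\frac12$-Hölder.

Fix one chart for each $Y$, and pass to a subsequence with $\bar h_j\to h^Y$ uniformly on $\Sigma_Y$. Then
$$
h_j-h^Y\circ\xi\to0\quad\text{in }L^1(\mathfrak m_U). \tag{2.2}
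$$
The bounds in (a) pass to $h^Y$. Also $|\nabla\bar h_j|^2\le\beta_j$, where $\beta_j(\xi)$ is a constant times the sum, over edge directions, of the averages of $|\partial_x|^2_{\Theta_j}$. By (2.1) the $\beta_j$ are bounded in $L^1$. Any weak limit $\beta$ gives (b).

*Step 2: changing the chart.* Let $U,U'$ be $Y$-charts sharing a point of $Y^\circ$. On a small neighbourhood $W$ of that point, $\mathfrak m_U\asymp\mathfrak m_{U'}$ and $\xi'=\xi+O(1/\lambda)$. Moreover $\xi_*(\mathfrak m_U|_W)\ge c\,d\xi$ on any compact subset of $\Sigma_Y^\circ$, for large $j$. So if (2.2) holds on $U$, every subsequential limit of the averages in $U'$ equals $h^Y$, and (2.2) holds on $U'$. Since $Y^\circ$ is connected, (2.2) holds on all $Y$-charts.

*Step 3: gluing.* Let $\Sigma_{Y'}$ be a face of $\Sigma_Y$, and let $U$ be the fixed $Y$-chart. Let $W\subset X_j\cap U$ be the set where $|z_k|>\frac12$ for all indices $k\le l$ that are not vertices of $\Sigma_{Y'}$. Normalize $\mathfrak m_U|_W$ to have mass one.

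Outside a subset of measure $O(1/\lambda)$, the set $W$ is covered by finitely many fixed $Y'$-charts $U'$. On these its measure is at most $C\mathfrak m_{U'}$, and $\xi'=\xi+O(1/\lambda)$. Hence $h_j-h^{Y'}(\mathrm{pr}\,\xi)\to0$ in $L^1(W)$, where $\mathrm{pr}$ is the projection to $\Sigma_{Y'}$.

Average over $(\theta,z')$ and use the uniform convergence $\bar h_j\to h^Y$. This gives $h^Y=h^{Y'}$ on $\Sigma_{Y'}$. So the $h^Y$ glue to a continuous function $h$, and $h_j\to h$ by (L1) and (L2). ∎

## 3. Convergence of the dual energy

On smooth $\omega_s$-psh functions, let
$$
E(u)=\frac1{(n+1)\int\omega_s^n}\sum_{k=0}^n\int u\,(\omega_s+i\partial\bar\partial u)^k\wedge\omega_s^{n-k}.
$$
This functional is nondecreasing and concave, has derivative $\mathrm{MA}$, and satisfies $E(u+c)=E(u)+c$.

A *density* on $X_s$ is a smooth $\rho>0$ with $\int\rho\,d\mu_s=1$. Put
$$
\mathcal E_s(\rho)=\sup_u\Big(E(u)-\int u\rho\,d\mu_s\Big).
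$$
By concavity, the supremum is attained at Yau's solution of $\mathrm{MA}(u)=\rho\mu_s$.

Li's uniform Skoda inequality [Li1, Theorem 1.3] says that $\int e^{-\alpha(u-\sup u)}d\mu_s\le C$ for all $\omega_s$-psh $u$, with $\alpha>0$ independent of $s$. By the Kołodziej-type estimate [DGG, Theorem A], it implies
$$
\mathrm{MA}(u)=\rho\mu_s,\quad\|\rho\|_{L^2(\mu_s)}\le A\quad\Longrightarrow\quad\operatorname{osc}u\le C_A. \tag{3.1}
$$

**Proposition 3.1.** *For every positive $\rho\in C(S)$ with $\int\rho\,d\mu_0=1$ there is a number $\mathcal E(\rho)$ such that $\mathcal E_{s_j}(\rho_j)\to\mathcal E(\rho)$ for all $s_j\to0$ and all densities $\rho_j\to\rho$.*

This is a variational counterpart, for general densities, of the convergence theorem of [Li3]. Comparing $L^2$ norms of sections with non-Archimedean norms is an idea from that paper. We give a direct proof, based on the following lemma.

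**Lemma 3.2.** *Let $u_j\to u$, where the $u_j$ are smooth and $\omega_{s_j}$-psh, and let $\varepsilon>0$. There are uniformly bounded smooth $\omega_s$-psh functions $w_s$, defined for all small $s\neq0$, such that:*

*(a) $u_j\le w_{s_j}+\varepsilon$ on $X_j$ for large $j$;*

*(b) $w_s\le u\circ\xi+O(1/\lambda)$ on each essential chart;*

*(c) $E(w_s)$ converges as $s\to0$.*

*Proof.* Fix $k\ge n+1$. For $\sigma\in H^0(X_j,\mathcal O(k))$, let $|\sigma|$ be the Fubini–Study norm and put
$$\|\sigma\|_j^2=\int|\sigma|^2e^{-2k\lambda u_j}d\mu_j .$$

*Step 1: peak sections.* We claim that for each $p\in X_j$ there is $\sigma\ne0$ with
$$
\|\sigma\|_j\le e^{C_1\lambda}\,|\sigma(p)|\,e^{-k\lambda u_j(p)}, \tag{3.2}
$$
where $C_1$ is independent of $j,k,p$.

We use this case of the Ohsawa–Takegoshi–Manivel theorem [Dem, Theorem 4.1]. On a compact Kähler $n$-fold $M$, let $f=(f_1,\dots,f_n)$ be sections of a Hermitian line bundle with curvature $\eta\ge0$. Suppose that $f$ vanishes transversally and $|f|\le e^{-1}$. If $L'$ has curvature at least $(n+1)\eta$, then any section $\varsigma$ of $K_M\otimes L'$ on $\{f=0\}$ extends to $M$ with squared $L^2$ norm at most $C_n\sum|\varsigma|^2/|\Lambda^ndf|^2$.

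Take $\eta=2\lambda\omega_{s_j}$, and use it also as the Kähler metric. By Bertini's theorem we can take for $f$ generic linear forms vanishing at $p$, with $|\Lambda^ndf|(p)\ge c_n$. Give $L'=\mathcal O(k)$ the metric $|\cdot|^2e^{-2(k-n-1)\lambda u_j}$. Extend a section supported at $p$ and divide by $\Omega$. In charts one sees that $\mu_s\le C|s|^{-2}\eta^n$. Since the $u_j$ are uniformly bounded, (3.2) follows.

*Step 2: definition of $w_s$.* Let $K=\mathbb C(\!(s)\!)$ and $V=H^0(X_K,\mathcal O(k))$. Each $a\in S$ defines a monomial valuation $v_a$ with $v_a(s)=1$. We evaluate it on sections using local frames on $\mathcal X$. If $\sigma=\sum_{\alpha\in\mathbb Z^{m+1}}c_\alpha(z')z^\alpha$ in an essential $Y$-chart, then
$$v_a(\sigma)=\min\{\langle\alpha,a\rangle:c_\alpha\not\equiv0\}\qquad(a\in\Sigma_Y).$$
The set
$$
\Lambda=\{\sigma\in V: v_a(\sigma)+ku(a)\ge0\text{ for all }a\in S\}
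$$
is the unit ball of a non-Archimedean norm on $V$. Hence it is a $\mathbb C[\![s]\!]$-lattice. Since $H^0(\mathcal X,\mathcal O(k))[s^{-1}]$ is dense in $V$, it contains a basis $\sigma_1,\dots,\sigma_r$ of $\Lambda$. These sections restrict to a basis of $H^0(X_s,\mathcal O(k))$ for small $s\ne0$. Set
$$
w_s=\frac1{2k\lambda}\log\sum_i|\sigma_i|^2 .
$$
The expansion of $\sigma_i$ in an essential chart has finitely many minimal exponents. So $|\sigma_i|\le Ce^{-\lambda'v_\xi(\sigma_i)}\le Ce^{k\lambda'u(\xi)}$, which gives (b).

*Step 3: boundedness and (c).* Principalize the fractional ideal of the $\sigma_i$ by a modification $\mathcal X'\to\mathcal X$ centred in $X_0$, with normal crossing central fibre $X_0'$. Locally $\sum|\sigma_i|^2=|f|^2e^\psi$, where $\psi$ is smooth and $f$ is a Laurent monomial in equations of the components of $X_0'$.

Thus $w_s$ is uniformly bounded. Near each component of $X_0'$, away from the double locus, it converges locally uniformly to a constant. The forms $\lambda\omega_s$ and $\lambda(\omega_s+i\partial\bar\partial w_s)$ are restrictions of fixed smooth semipositive forms on $\mathcal X'$. Since $[X_s]\to[X_0']$ as currents, the normalized mixed measures in $E(w_s)$ converge weakly to measures that do not charge the double locus. This proves (c).

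*Step 4: an upper bound for $u_j$.* In an essential chart,
$$
u_j\le u\circ\xi+o(1) \tag{3.3}
$$
uniformly for $\xi$ in a compact subset of $\Sigma_Y^\circ$ and $z'$ in the polydisc of radius $\frac12$.

Indeed, $u_j$ is psh up to adding a function of size $O(1/\lambda)$. Apply the submean inequality on a polydisc of radius $\epsilon\lambda$ in $\log z_1,\dots,\log z_m$ and radius $\frac12$ in $z'$. The averaging measure pushes forward to a measure at most $C_\epsilon\mathfrak m_U$, on whose support $\xi$ varies by $O(\epsilon)$. Let $j\to\infty$ and then $\epsilon\to0$.

*Step 5: proof of (a).* For a unit vector $\mathbf b\in\mathbb C^r$ put $\sigma_{\mathbf b}=\sum b_i\sigma_i$. We claim that, for large $j$,
$$
\|\sigma_{\mathbf b}\|_j\ge e^{-2\lambda}\quad\text{for all unit vectors }\mathbf b. \tag{3.4}
$$
Otherwise this fails along a subsequence for vectors $\mathbf b_j\to\mathbf b$. Since $\sigma_{\mathbf b}\notin s\Lambda$, some point $a$ of an open $m$-face satisfies $v_a(\sigma_{\mathbf b})+ku(a)<1$. So in an essential chart there is an exponent $\alpha$ with $c_\alpha^{\mathbf b}\not\equiv0$ and $\langle\alpha,\xi\rangle+ku(\xi)<1$ for $\xi$ near $a$.

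Write $\mathbf 1=(1,\dots,1)$. As $\sigma_i\in\Lambda$, no $\sigma_i$ contains a monomial $z^{\alpha-q\mathbf 1}$ with $q\ge1$. On the tori $\{\xi,z'\text{ fixed}\}\subset X_j$, the Fourier component of $\sigma_{\mathbf b_j}$ with the character of $z^\alpha$ is therefore
$$
\sum_{q\ge0}c^{\mathbf b_j}_{\alpha+q\mathbf 1}(z')\,(c_Us_j)^qz^\alpha=\big(c_\alpha^{\mathbf b}(z')+o(1)\big)z^\alpha .
$$
Parseval's identity, (L1) and (3.3) give $\|\sigma_{\mathbf b_j}\|_j\ge e^{-(1+o(1))\lambda}$. This contradiction proves (3.4).

Normalize the section in (3.2) to be some $\sigma_{\mathbf b}$. Then $|\sigma_{\mathbf b}|\le e^{k\lambda w_{s_j}}$, so (3.2) and (3.4) give $u_j\le w_{s_j}+(C_1+2)/k$. Take $k$ large. ∎

*Proof of Proposition 3.1.* Let $(s_j,\rho_j)$ and $(s_j',\rho_j')$ be two sequences with limit $\rho$. Pass to a subsequence realizing $\limsup\mathcal E_{s_j}(\rho_j)$. By (3.1) and Lemma 2.1 we may assume that the maximizers $u_j$, normalized by $\sup u_j=0$, converge to some $u$. Lemma 3.2 and (L2) give
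$$
\limsup\mathcal E_{s_j}(\rho_j)\le\lim_{s\to0}E(w_s)-\int u\rho\,d\mu_0+\varepsilon\le\liminf\mathcal E_{s_j'}(\rho_j')+\varepsilon .
$$
The two sequences and $\varepsilon$ were arbitrary. ∎

## 4. Uniform geometric estimates

Call a Kähler metric $\omega=\omega_s+i\partial\bar\partial u$, with $\nu=\mathrm{MA}(u)=e^F\mu_s$, *$A$-controlled* if $|F|,|\nabla F|,|\Delta F|\le A$. Its Ricci form is $-i\partial\bar\partial F$, so
$$
\mathrm{Rc}=-\tfrac12\big(\nabla^2F+\nabla^2F(J\cdot,J\cdot)\big),\qquad R=-\Delta F. \tag{4.1}
$$
The next lemma uses maximum principle arguments of the type found in [GZ, ST].

**Lemma 4.1.** *We have*
$$|\varphi_{s,t}|\le C,\qquad |F_{s,t}|\le C(t^{-1}+t^{-1/2}),\qquad \|\varphi_{s,t}\|_{L^1(\mu_s)}\le C\sqrt t .$$
*For $t\in[\delta,\infty]$ the metric $\omega_{s,t}$ is $A_\delta$-controlled.*

*Proof.* Let $\mathrm{MA}(\psi)=\mu_s$ with $-C_0\le\psi\le0$, using (3.1). Put $v=\varphi-\psi$ and $\Box=\partial_t-\Delta$. The maximum principle gives $0\le v\le C_0$.

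We have $\Box F=0$. By the arithmetic–geometric mean inequality,
$$
\Box v=F-n+\mathrm{tr}_{\omega_{s,t}}\omega_{s,\infty}\ge F-n+ne^{-F/n}.
$$
The elementary inequality $y-n+ne^{-y/n}\pm\epsilon y+n\epsilon^2\ge0$ holds for all real $y$. The plus sign is allowed for all $\epsilon>0$, and the minus sign for $0<\epsilon\le1$. Hence $v\pm\epsilon tF+n\epsilon^2t$ is a supersolution and stays nonnegative. Optimizing in $\epsilon$ gives
$$
-Ct^{-1/2}\le F\le C(t^{-1}+t^{-1/2}).
$$
In particular $\varphi\ge-C\sqrt t$. Jensen's inequality gives $\int F\,d\mu_s\le0$, so $\int\varphi\,d\mu_s\le0$. The $L^1$ bound follows.

Next, $\Box|\nabla F|^2=-2|\nabla^2F|^2$ and $\Box F^2=-2|\nabla F|^2$. So $2(t-\delta/3)|\nabla F|^2+F^2$ is a subsolution for $t\ge\delta/3$, and $|\nabla F|^2\le B_\delta$ for $t\ge2\delta/3$.

Finally $\Box R=2|\mathrm{Rc}|^2\ge R^2/n$, so $R\ge-n/t$. By (4.1), $|\mathrm{Rc}|\le|\nabla^2F|$. Hence $\Box(R+2|\nabla F|^2)\le-R^2/n$, and comparison with the corresponding ODE gives $R\le2B_\delta+n/(t-2\delta/3)$. ∎

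Let $H_\tau$ be the heat kernel of a fixed metric with respect to $\nu$. Let $G$ be its Green operator, equal to $(-\Delta)^{-1}$ on functions of mean zero and to $0$ on constants.

**Proposition 4.2.** *For $A$-controlled metrics the following hold with uniform constants.*

*(a) $\nu(B(p,r))\ge cr^{2n}$ for $r\le1$, and the diameter is bounded.*

*(b) $\nu$ is doubling, and a $(1,\kappa)$-Poincaré inequality holds for some $\kappa<2$.*

*(c) For $0<\eta<1$ and $\tau\le\tau_\eta$,*
$$C_\eta^{-1}e^{-(1+\eta)d(p,q)^2/4\tau}\le H_\tau(p,q)\le C_\eta\tau^{-n}e^{-(1-\eta)d(p,q)^2/4\tau}.$$

*(d) $\|Gf\|_\infty+\|\nabla Gf\|_\infty\le C\|f\|_\infty$.*

*Proof. Step 1: a Kato bound.* We show that
$$
\sup_p\int_0^\tau\!\!\int|\mathrm{Rc}|\,H_{\tau'}(p,\cdot)\,d\nu\,d\tau'\le C\sqrt\tau\qquad(\tau\le1). \tag{4.2}
$$
Bounds of Kato type were obtained for the Fano flow in [TZ]. The argument here needs no non-collapsing assumption.

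Write $H=H_\tau(p,\cdot)=e^f$, and put $I=\int|\nabla f|^2H\,d\nu$ and $I_2=\int|\nabla^2f|^2H\,d\nu$. Integration by parts gives
$$I=-\int\Delta f\,H\le\sqrt{2nI_2},\qquad \int|\nabla f|^4H\le C\int|\nabla f|^2|\nabla^2f|\,H .$$
The second inequality implies $\int|\nabla f|^4H\le CI_2$. For $W=\nabla f$ or $W=J\nabla f$,
$$
\int\nabla^2F(W,W)H=-\int\big\langle\nabla F,\ \nabla_WW+(\operatorname{div}W+\langle W,\nabla f\rangle)W\big\rangle H .
$$
The right side is bounded in absolute value by $C\sqrt{II_2}$. By (4.1) and Bochner's formula,
$$
\frac{dI}{d\tau}=-2I_2-2\int\mathrm{Rc}(\nabla f,\nabla f)H\le-I_2+CI\le-\frac{I^2}{2n}+CI .
$$
Hence $I\le C/\tau$ for $\tau\le1$. By (4.1) and the contracted Bianchi identity,
$$
\int|\mathrm{Rc}|^2H=-\int\langle\mathrm{Rc},\nabla^2F\rangle H
=\int\Big(\tfrac12R^2-\tfrac12R\langle\nabla F,\nabla f\rangle+\mathrm{Rc}(\nabla F,\nabla f)\Big)H .
$$
Therefore $\int|\mathrm{Rc}|^2H\le C(1+I)\le C/\tau$, and (4.2) follows by Cauchy–Schwarz.

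*Step 2: known consequences of (4.2).* By [Car], in the form recorded in [CMT, §2.2], there is a uniform $T>0$ with the following properties. Doubling and the $L^2$ Poincaré inequality hold on balls of radius at most $\sqrt T$. For $\tau\le T$,
$$
H_\tau(p,p)\asymp\frac1{\nu(B(p,\sqrt\tau))},\qquad
|\nabla_pH_\tau(p,q)|\le\frac{Ce^{-d(p,q)^2/5\tau}}{\sqrt\tau\,\nu(B(p,\sqrt\tau))}, \tag{4.3}
$$
and the Li–Yau inequality holds in the form
$$
\gamma^{-1}|\nabla\log H|^2-\partial_\tau\log H\le n\gamma/\tau,\qquad\gamma(\tau)=e^{C\tau^{1/4}}. \tag{4.4}
$$

*Step 3: balls of a fixed radius.* Let $B=B(p,\sqrt T)$ and $b=\nu(B)$. Choose a smooth $0\le\chi_1\le1$ supported in $B$ and equal to $1$ on $\frac34B$. Normalize $1+b^{-1/2}\chi_1$ to a probability density $\rho$ for $\nu$. Then $\int\rho^2d\nu\le4$, and $\rho\ge\frac12b^{-1/2}$ on $\frac34B$.

Solve $\mathrm{MA}(u+v)=\rho\nu$. By (3.1), $\operatorname{osc}v\le C$. The inequality $\operatorname{tr}M-n\ge\log\det M$ for positive Hermitian matrices gives $\Delta v\ge\log\rho$.

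Let $\chi$ be a cutoff supported in $\frac34B$, equal to $1$ on $\frac12B$, with $|\nabla\chi|\le C$. Integration by parts gives
$$\int\chi^2e^v\Delta v\,d\nu\le\int e^v|\nabla\chi|^2d\nu .$$
Thus $\log(\frac12b^{-1/2})\,\nu(\frac12B)\le C\nu(B)$. By doubling, $b\ge c$. Packing disjoint balls along a geodesic now bounds the diameter.

*Step 4: conclusion.* The function $(\gamma-1)/\tau$ is integrable at $0$. So (4.4) gives
$$H_\tau(p,p)\le C\tau^{-n}H_T(p,p)\le C\tau^{-n}.$$
With (4.3), this proves (a).

By the diameter bound, doubling and the $L^2$ Poincaré inequality hold at all scales. The quantitative self-improvement theorem of Keith and Zhong [KZ] gives (b).

An on-diagonal bound $C\tau^{-n}$ implies the Gaussian upper bound in (c), by [Gri, Theorem 1.1]. For the lower bound, fix a small $\eta'>0$ and integrate (4.4) along a minimizing geodesic during the time interval $[\eta'\tau,\tau]$. Since $H_{\eta'\tau}(p,p)\ge1$, this gives
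$$H_\tau(p,q)\ge(\eta')^{n\gamma(\tau)}\exp\Big(-\frac{\gamma(\tau)\,d(p,q)^2}{4(1-\eta')\tau}\Big).$$

In particular $H_T\ge c$. So the oscillation of $e^{\tau\Delta}f$ decays exponentially at a uniform rate. By (4.3) and doubling, $\|\nabla e^{\tau\Delta}f\|_\infty\le C\tau^{-1/2}\|f\|_\infty$ for $\tau\le T$. Integrating in $\tau$ gives (d). ∎

## 5. The limiting volume form determines the limit space

In this section $\omega_j=\omega_{s_j}+i\partial\bar\partial u_j$ are $A$-controlled, the $u_j$ are uniformly bounded, $\nu_j=\mathrm{MA}(u_j)=e^{F_j}\mu_j$, and $F_j\to F$. Put $\nu=e^F\mu_0$.

**Lemma 5.1.** *Let $g_j$ be smooth and uniformly bounded, with $\int g_j\,d\nu_j=0$. Then, for small $\epsilon$ and uniformly in $j$,*
$$
\mathcal E_{s_j}\big((1+\epsilon g_j)e^{F_j}\big)=\mathcal E_{s_j}(e^{F_j})-\epsilon\int u_jg_j\,d\nu_j+\frac{\epsilon^2}2\int g_jG_jg_j\,d\nu_j+O(|\epsilon|^3).
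$$

*Proof.* Solve $\mathrm{MA}(u_j+v_\epsilon)=(1+\epsilon g_j)\nu_j$ with $\int v_\epsilon\,d\nu_j=0$. The solution is smooth in $\epsilon$, and the derivative of the left side of the expansion is $-\int(u_j+v_\epsilon)g_j\,d\nu_j$.

As in Step 3 above, $\Delta v_\epsilon\ge\log(1+\epsilon g_j)$. So $r_\epsilon:=\Delta v_\epsilon-\epsilon g_j\ge-C\epsilon^2$. Since $r_\epsilon$ has mean zero, $\|r_\epsilon\|_{L^1(\nu_j)}\le2C\epsilon^2$. By Proposition 4.2(d),
$$
-\int v_\epsilon g_j\,d\nu_j=\int(\epsilon g_j+r_\epsilon)\,G_jg_j\,d\nu_j=\epsilon\int g_jG_jg_j\,d\nu_j+O(\epsilon^2).
$$
Integrate in $\epsilon$. ∎

**Theorem 5.2.** *There is a continuous pseudometric $d_F$ on $S$, depending only on $F$ and the degeneration, such that*
$$d_j(p,q)-d_F(\mathrm{Log}\,p,\mathrm{Log}\,q)\to0\quad\text{in }L^1(\mu_j\otimes\mu_j).$$
*Let $P:S\to Z=S/\{d_F=0\}$ be the quotient map. Then $P$ is $\frac12$-Hölder on each face, and $(X_j,d_j,\nu_j)\to(Z,d_F,P_*\nu)$ in the measured Gromov–Hausdorff topology.*

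*Proof. Step 1: subsequential limits.* By Proposition 4.2(a) and Gromov's theorem, along a subsequence there are a compact space $Z$ and Borel $o(1)$-isometries $\psi_j:X_j\to Z$. Choose a dense sequence $y_k\in Z$ and points $p_{k,j}$ with $\psi_j(p_{k,j})\to y_k$. By Lemma 2.1 we may assume that $d_j(p_{k,j},\cdot)\to h_k$ for every $k$. We may also assume that $(\mathrm{Log},\psi_j)_*\nu_j$ converges weakly to a measure $\varpi$ on $S\times Z$.

Every $(a,y)\in\operatorname{supp}\varpi$ satisfies $h_k(a)=d_Z(y_k,y)$ for all $k$, so $a$ determines $y$. The support projects onto $S$ because its first marginal is $\nu$. It projects onto $Z$ by Proposition 4.2(a). So it is the graph of a surjection $P:S\to Z$, and
$$
d(a,b):=d_Z(Pa,Pb)=\sup_k|h_k(a)-h_k(b)|. \tag{5.1}
$$
Thus $P$ is $\frac12$-Hölder on faces, and $\int d_Z(\psi_j,P\circ\mathrm{Log})\,d\nu_j\to0$. This proves all the assertions along the subsequence, with $d$ in place of $d_F$. It remains to show that $F$ determines $d$.

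*Step 2: the Green operators.* Let $g_j\to g$ be smooth with $\int g_j\,d\nu_j=0$. Add the expansions of Lemma 5.1 for $\pm\epsilon$ and apply Proposition 3.1. The upper and lower limits of $\int g_jG_jg_j\,d\nu_j$ both lie within $O(|\epsilon|)$ of
$$
\epsilon^{-2}\big[\mathcal E((1+\epsilon g)e^F)+\mathcal E((1-\epsilon g)e^F)-2\mathcal E(e^F)\big].
$$
So the limit exists and depends only on $F$ and $g$. Subtracting means and polarizing, we see that $\lim\int f_jG_jg_j\,d\nu_j$ exists and depends only on $F,f,g$, for all smooth $f_j\to f$ and $g_j\to g$.

By Proposition 4.2(d) and Lemma 2.1, every subsequence of $G_jg_j$ has a convergent subsequence. The pairings above determine its limit. Hence $G_jg_j\to Gg$, for an operator $G$ on $C(S)$ that depends only on $F$. By iteration, $G_j^kg_j\to G^kg$ for all $k$.

*Step 3: the distance.* The $G_j$ are self-adjoint, with spectra in a fixed interval $[0,C]$. On functions of mean zero, $e^{\tau\Delta_j}=\phi_\tau(G_j)$, where $\phi_\tau(x)=e^{-\tau/x}$ extends continuously to $[0,C]$. By polynomial approximation,
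$$
\mathcal H_\tau(f,g):=\lim_j\int f_j\,e^{\tau\Delta_j}g_j\,d\nu_j
$$
exists and depends only on $F,f,g,\tau$.

Take $f,g\ge0$, both nonzero. Proposition 4.2(c) and Step 1 give
$$
C_\eta^{-1}\iint f(a)g(b)\,e^{-\frac{(1+\eta)d(a,b)^2}{4\tau}}d\nu\,d\nu\le\mathcal H_\tau(f,g)\le C_\eta\tau^{-n}\iint f(a)g(b)\,e^{-\frac{(1-\eta)d(a,b)^2}{4\tau}}d\nu\,d\nu .
$$
Since $d$ is continuous and $\nu$ has full support, we obtain Varadhan's formula
$$
\lim_{\tau\to0}\big(-4\tau\log\mathcal H_\tau(f,g)\big)=d(\operatorname{supp}f,\operatorname{supp}g)^2 .
$$
Shrinking the supports to points shows that $F$ determines $d$. ∎

## 6. Uniqueness of the limit flow and proof of Theorem A

**Proposition 6.1.** *There are functions $F_t\in C(S)$, $t\in(0,\infty]$, with $F_\infty=0$, such that $F_{s_j,t_j}\to F_t$ whenever $s_j\to0$ and $t_j\to t$.*

*Proof.* The case $t=\infty$ follows from Lemma 4.1. For $t\ge\delta$, that lemma bounds both $\partial_t\varphi=F$ and $\partial_tF=\Delta F$.

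By Lemma 2.1 and a diagonal argument, every sequence $s_j\to0$ therefore has a subsequence along which $\varphi_{s_j,t}\to\varphi_t$ and $F_{s_j,t}\to F_t$ for all $t>0$. The path $t\mapsto\varphi_t\in C(S)$ is $C^1$ with derivative $F_t$. The $\varphi_t$ are equicontinuous and satisfy $\|\varphi_t\|_{L^1(\mu_0)}\le C\sqrt t$, so $\varphi_t\to0$ uniformly as $t\to0$.

It suffices to show that a second limit $(\varphi_t',F_t')$, obtained along another sequence $s_j'$, coincides with the first.

Fix $t>0$ and put $\rho=e^{F_t'}$. Choose densities $\rho_j\to\rho$ on the *first* sequence of fibres, and solve $\mathrm{MA}(u_j)=\rho_j\mu_j$. After normalizing and passing to a subsequence, $u_j\to u$.

Let $g\in C(S)$ with $\int g\rho\,d\mu_0=0$. Using $u_j$ as a competitor in the definition of $\mathcal E_{s_j}$ gives
$$\mathcal E((1+\epsilon g)\rho)\ge\mathcal E(\rho)-\epsilon\int ug\rho\,d\mu_0 .$$
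Lemma 5.1, applied along $s_j'$, gives
$$\mathcal E((1+\epsilon g)\rho)=\mathcal E(\rho)-\epsilon\int\varphi_t'g\rho\,d\mu_0+O(\epsilon^2).$$
Both hold for either sign of $\epsilon$, so $u-\varphi_t'$ is constant. We may thus assume $u_j\to\varphi_t'$.

For smooth nondecreasing $\chi$, integration by parts on $X_j$ gives
$$\int\chi(\varphi_{s_j,t}-u_j)\,\big(\mathrm{MA}(\varphi_{s_j,t})-\mathrm{MA}(u_j)\big)\le0 .$$
In the limit,
$$
\int_S\chi(\varphi_t-\varphi_t')\,(e^{F_t}-e^{F_t'})\,d\mu_0\le0 .
$$
Let $M(t)=\max_S(\varphi_t-\varphi_t')$. Take $\chi\ge0$ positive exactly on $(M(t)-\eta,\infty)$, with $\eta$ small. The last inequality then shows that $F_t\le F_t'$ at some maximum point of $\varphi_t-\varphi'_t$.

The function $M$ is locally Lipschitz. Where it is differentiable, its derivative equals $F_t(a)-F_t'(a)$ for *every* maximum point $a$. Hence $M$ is nonincreasing. Since $M(0+)=0$, we get $\varphi_t\le\varphi_t'$. By symmetry $\varphi_t=\varphi_t'$, and so $F_t=F_t'$. ∎

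*Proof of Theorem A.* By Lemma 4.1, Proposition 6.1 and Theorem 5.2, there are spaces $\mathbf Z_t$ such that $\mathbf X_{s_j,t_j}\to\mathbf Z_t$ whenever $s_j\to0$ and $t_j\to t\in(0,\infty]$. On the compact interval $[\delta,\infty]$, this implies continuity of $t\mapsto\mathbf Z_t$ and uniform convergence in the Gromov–Hausdorff–Prokhorov metric.

The volume bound is Proposition 4.2(a). Its exponent is optimal because $X_s$ has real dimension $2n$.

For $t=0$, join two points of $X_s\cap U$ by a path linear in $(\xi,\theta,z')$. Its Euclidean length is bounded, because $|z_0|,\dots,|z_l|$ are monotone along it. The connected manifold $X_s$ is covered by a fixed finite set of charts. So $\operatorname{diam}(X_s,\omega_s)\le C\lambda^{-1/2}\to0$. ∎

## 7. Proof of Theorem B

Fix $t\in(0,\infty]$ and a sequence $s_j\to0$, and use the notation of §5. Theorem 5.2 and Proposition 6.1 give the map $P=P_t$, the formula for $\nu_t$, and part 1. If $m=0$, then $S$ is a point and there is nothing more to prove. Assume $m\geq1$.

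**Coordinates of bounded energy.** Let $x_i=-\lambda^{-1}\log|1_{D_i}|$, where the canonical section $1_{D_i}$ is measured in a smooth metric with $|1_{D_i}|\le1$. On $X_s$ we have $0\le x_i\le C$ and $\pm i\partial\bar\partial x_i\le C\omega_s$. Since $\int\mathrm{tr}_{\omega_j}\omega_{s_j}\,d\nu_j=n$,
$$\int|\nabla x_i|^2d\nu_j=-\int x_i\Delta x_i\,d\nu_j\le C .$$

For each stratum $Y$, choose a smooth function $\chi_Y$ on $\mathcal X$ that equals $1$ near $Y$ and $0$ near the other components of $\bigcap_{D_i\supset Y}D_i$. Let $\mathbf x_j$ be the vector-valued function on $X_j$ with components $\chi_Y\min_{D_i\supset Y}x_i$. On the support of $d\chi_Y$ the minimum is $O(1/\lambda)$, and $|\nabla\chi_Y|^2\le C\lambda\,\mathrm{tr}_{\omega_j}\omega_{s_j}$. Hence
$$
\int|\nabla\mathbf x_j|^2d\nu_j\le C. \tag{7.1}
$$

By (L1) and (L2), $\mathbf x_j\to\mathbf x$. On faces containing $\Sigma_Y$, the $Y$-component of $\mathbf x$ is the least barycentric coordinate belonging to a vertex of $\Sigma_Y$. On other faces it is zero. These components determine the open face containing a point and its barycentric coordinates. So $\mathbf x$ is continuous and injective on $S$, and $|\mathbf x(a)-\mathbf x(b)|\ge|a-b|$ on each face.

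**A lower bound for $d$.** By Proposition 4.2(b) and [HK, Theorem 3.2],
$$|\mathbf x_j(p)-\mathbf x_j(q)|\le d_j(p,q)\,(g_j(p)+g_j(q)),\qquad g_j=C\big(\mathcal M|\nabla\mathbf x_j|^\kappa\big)^{1/\kappa},$$
where $\mathcal M$ is the maximal operator. Since $\kappa<2$, (7.1) and the maximal theorem bound $g_j$ in $L^2$. So along a subsequence $\mathrm{Log}_*(g_j\mu_j)\to g\mu_0$, with $g\in L^2(\mu_0)$.

Integrate the inequality against products of nonnegative continuous functions of $\mathrm{Log}\,p$ and $\mathrm{Log}\,q$, and pass to the limit. Set $g=\infty$ outside its Lebesgue points in the open $m$-faces. We obtain
$$
|\mathbf x(a)-\mathbf x(b)|\le d(a,b)\,(g(a)+g(b))\qquad\text{whenever }g(a),g(b)<\infty. \tag{7.2}
$$
In particular, $P$ is injective on $\{g<\infty\}$.

**Proof of part 2.** By Lemma 2.1(b), the functions $h_k$ of (5.1) satisfy $|\nabla h_k|^2d\xi\le\beta$ for a single finite measure $\beta$. The Euclidean maximal function estimate for Sobolev functions gives, on each open $m$-face,
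$$
d(a,b)\le C|a-b|\big((\mathcal M\beta)^{1/2}(a)+(\mathcal M\beta)^{1/2}(b)\big).
$$
Together with (7.2), this shows that $P$ is bi-Lipschitz on the intersection of each open $m$-face with $\{g\le k,\ \mathcal M\beta\le k\}$, for $k\in\mathbb N$. These sets cover almost all of $S$. On their images, $\nu_t$ is equivalent to $m$-dimensional Hausdorff measure.

**Proof of part 3: injectivity.** Call a chord $\ell$ *good* if $\int_\ell g^2<\infty$. By Fubini's theorem almost every chord is good. We show that $P$ is injective on the union of the good chords.

Suppose $a_1\ne a_2$ lie on good chords and $Pa_1=Pa_2$. Choose nondegenerate segments $\ell_i\ni a_i$ in these chords such that $|\mathbf x(b_1)-\mathbf x(b_2)|\ge c>0$ for all $b_i\in\ell_i$.

The function $r=d(a_1,\cdot)$ is a uniform limit of some of the $h_k$. So $r\in W^{1,2}(\ell_i)$ by Lemma 2.1(a). It vanishes at $a_i$. It does not vanish identically on $\ell_i$, because $P$ is injective on $\{g<\infty\}$. So both sets $r(\ell_i)$ contain an interval $[0,r_0]$ with $r_0>0$.

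Put $N_i(\varrho)=\sum_{b\in\ell_i,\ r(b)=\varrho}g(b)$. By (7.2),
$$N_1(\varrho)+N_2(\varrho)\ge\frac c{2\varrho}\qquad(0<\varrho<r_0).$$
But the area formula gives $\int N_i\,d\varrho=\int_{\ell_i}g|r'|<\infty$. This is a contradiction.

**Proof of part 3: connected fibres.** Suppose $P^{-1}(y)=K_0\sqcup K_1$, with $K_0,K_1$ compact and nonempty. Choose a bounded Lipschitz function $f$ that equals $i$ on an open neighbourhood $O_i$ of $\mathbf x(K_i)$, for $i=0,1$. Let $L\ge1$ be the dilation factor in the Poincaré inequality. For small $r$, compactness gives
$$\mathbf x\big(P^{-1}\bar B(y,2Lr)\big)\subset O_0\cup O_1 .$$
Choose $p_j$ with $\psi_j(p_j)\to y$. Put $B_j=B(p_j,r)$ and $f_j=f\circ\mathbf x_j$.

The subset of $LB_j$ where $\nabla f_j\ne0$ has measure tending to zero. By (7.1), Hölder's inequality and $\kappa<2$, we get $\int_{LB_j}|\nabla f_j|^\kappa d\nu_j\to0$. By the Poincaré inequality, $f_j$ is asymptotically constant in $L^1(B_j)$.

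However, the two open sets $P^{-1}B(y,r/2)\cap\mathbf x^{-1}(O_i)$ are nonempty. So $f_j$ takes each of the values $0$ and $1$ on a subset of $B_j$ whose measure is bounded below. This is a contradiction.

**Proof of part 4.** If $m=1$, every edge is a good chord, so $P$ is injective.

If $m=2$, a fibre has at most one point on the good chords. Its intersection with a closed triangle therefore has null projections along two edge directions, and so is totally disconnected. A finite union of compact totally disconnected subsets of a metric space is totally disconnected. The fibre is also connected, so it is a point.

In both cases $P$ is a continuous bijection of compact Hausdorff spaces, hence a homeomorphism. ∎

## References

- [BJ] S. Boucksom, M. Jonsson, *Tropical and non-Archimedean limits of degenerating families of volume forms*, J. Éc. polytech. Math. 4 (2017).
- [Cao] H.-D. Cao, *Deformation of Kähler metrics to Kähler–Einstein metrics on compact Kähler manifolds*, Invent. Math. 81 (1985).
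- [Car] G. Carron, *Geometric inequalities for manifolds with Ricci curvature in the Kato class*, Ann. Inst. Fourier 69 (2019).
- [CMT] G. Carron, I. Mondello, D. Tewodrose, *Limits of manifolds with a Kato bound on the Ricci curvature. II*, arXiv:2205.01956.
- [Dem] J.-P. Demailly, *On the Ohsawa–Takegoshi–Manivel $L^2$ extension theorem*, Progr. Math. 188 (2000).
- [DGG] E. Di Nezza, V. Guedj, H. Guenancia, *Families of singular Kähler–Einstein metrics*, J. Eur. Math. Soc. 25 (2023).
- [Gri] A. Grigor'yan, *Gaussian upper bounds for the heat kernel on arbitrary manifolds*, J. Differential Geom. 45 (1997).
- [GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).
- [GZ] V. Guedj, A. Zeriahi, *Regularizing properties of the twisted Kähler–Ricci flow*, J. reine angew. Math. 729 (2017).
- [Han] J. Han, *Parabolic Monge–Ampère equations on a family of Calabi–Yau manifolds*, arXiv:2610.01202.
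- [HK] P. Hajłasz, P. Koskela, *Sobolev met Poincaré*, Mem. Amer. Math. Soc. 145 (2000).
- [KS] M. Kontsevich, Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, Progr. Math. 244 (2006).
- [KZ] S. Keith, X. Zhong, *The Poincaré inequality is an open ended condition*, Ann. of Math. 167 (2008).
- [Li1] Y. Li, *Uniform Skoda integrability and Calabi–Yau degeneration*, Anal. PDE 17 (2024).
- [Li2] Y. Li, *Survey on the metric SYZ conjecture and non-archimedean geometry*, arXiv:2204.11363.
- [Li3] Y. Li, *Degeneration of Calabi–Yau metrics and canonical basis*, arXiv:2505.11087.
- [Li4] Y. Li, *Valuative independence and metric SYZ conjecture*, arXiv:2605.00516.
- [LT] Y. Li, V. Tosatti, *Diameter bounds for degenerating Calabi–Yau metrics*, J. Differential Geom. 127 (2024).
- [NX] J. Nicaise, C. Xu, *The essential skeleton of a degeneration of algebraic varieties*, Amer. J. Math. 138 (2016).
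- [OO] Y. Odaka, Y. Oshima, *Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan–Shalen type*, MSJ Memoirs 40 (2021).
- [ST] J. Song, G. Tian, *Bounding scalar curvature for global solutions of the Kähler–Ricci flow*, Amer. J. Math. 138 (2016).
- [SZ] S. Sun, R. Zhang, *Complex structure degenerations and collapsing of Calabi–Yau metrics*, arXiv:1906.03368.
- [TZ] G. Tian, Q. S. Zhang, *A compactness result for Fano manifolds and Kähler Ricci flows*, Math. Ann. 362 (2015).
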